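\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumerate}
\renewcommand{\thesection}{\S\arabic{section}}
\renewcommand{\thesubsection}{\arabic{section}.\arabic{subsection}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\title{Analytic elliptic points without invariant tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

Near a non-degenerate minimum of a Hamiltonian the energy levels are small spheres, and the ergodic hypothesis asks that the flow be ergodic on them. KAM theory usually forbids this: when the Birkhoff normal form is non-degenerate, invariant tori fill most of the neighbourhood. Herman conjectured that, for analytic systems, Diophantine frequencies alone force a positive measure of tori \cite{Herman}. In two degrees of freedom this is a theorem of R\"ussmann \cite{Russmann}. Garay built his theory of scaled vector spaces with this conjecture in view \cite{Garay}. See \cite{EFK} for partial results and \cite{GvS} for a proposed proof.

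If both analyticity and the Diophantine condition are dropped, the picture is reversed. With the method of successive conjugations \cite{AK}, Katok obtained in 1973 smooth ergodic perturbations of periodic Hamiltonian flows \cite{Katok}. Le Roux and Seyfaddini constructed smooth Hamiltonian diffeomorphisms of toric manifolds with the least possible number of ergodic measures \cite{LS}.

It has been much less clear what analyticity alone implies. The conjugations have large derivatives, their complex singularities approach the real domain, and the limit is in general only smooth \cite{FKa}. In their problem list for the 2018 Congress, Fayad and Krikorian ask for an analytic Hamiltonian with a non-resonant elliptic equilibrium that is not accumulated by a positive measure of tori \cite{FKr}. Behind this lies the following question.

\medskip
\emph{Can the ergodic hypothesis hold throughout a neighbourhood of an elliptic equilibrium of a real analytic Hamiltonian?}
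\medskip

The known analytic constructions stop short of this. Those of Fayad and Katok on odd spheres preserve a volume but no symplectic form \cite{FKa2}. Those of Farr\'e and Fayad concern an invariant torus and not an equilibrium \cite{FF}. The unstable equilibria of \cite{Fayad,FPSS} rest on an indefinite quadratic part. The closest work is that of Berger, who constructed analytic transitive pseudo-rotations of the cylinder, the disc and the sphere, and thereby unstable elliptic points of surface maps \cite{Berger1,Berger2}. Delaporte refined these to maps with finitely many ergodic measures \cite{Delaporte}. We know of no analytic symplectic example in higher dimension that is ergodic near an elliptic point.

We answer the question affirmatively, in any number $n\ge2$ of degrees of freedom.

\medskip
\emph{For a residual set of positive frequency vectors, the harmonic oscillator has arbitrarily small analytic perturbations, with the same quadratic part, that are ergodic on every energy level near the equilibrium. Each level carries only finitely many ergodic measures, exactly $n$ periodic orbits, and no quasi-periodic torus of dimension two or more.}
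\medskip

We also prove that every compact symplectic toric manifold, for instance $\C\mathbb P^d$, carries an ergodic analytic Hamiltonian diffeomorphism with finitely many periodic points, all elliptic. So in every dimension, for flows and for maps, Herman's conjecture becomes false when ``Diophantine'' is replaced by ``non-resonant''. The proof gives no explicit arithmetic condition, and we do not decide whether every non-Bruno frequency can occur.

From Berger we take the idea of using entire maps of a complex cylinder and correcting them where the action-angle variables degenerate. He makes the correction by deforming the complex structure. We make it with a splitting lemma along the level sets of a single polynomial, the product of the actions. This works in any dimension and on each coordinate subspace separately.

The article is organised as follows.

In \S1 we introduce action-angle charts on a fixed complex ball.

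In \S2 we prove the surgery theorem: a chart can be changed drastically on the real domain while the dynamics hardly changes on the complex ball.

In \S3 we construct the real changes of variables that spread out the invariant tori.

In \S4 we prove the theorem on equilibria, and in \S5 the theorem on toric manifolds.

In \S6 we return to Herman's conjecture and give an application to Finsler metrics.

\section{Action-angle charts}

\subsection{Notation}
We write $z=(\xi,\eta)\in\C^n\times\C^n$. The real points are the fixed points of $\tau(\xi,\eta)=(\bar\eta,\bar\xi)$. They are identified with $\R^{2n}$ by $\xi=(x+iy)/\sqrt2$. A holomorphic function, map or form is \emph{real} if it is compatible with $\tau$. Put
$$I_j=\xi_j\eta_j,\qquad \theta_j=\frac1{2i}\log\frac{\xi_j}{\eta_j},\qquad \sigma_0=\sum_j dI_j\wedge d\theta_j=\sum_j dx_j\wedge dy_j .$$
At complex points $\theta_j$ is defined modulo $\pi$. At real points we take $\theta_j=\arg\xi_j$, modulo $2\pi$. The torus $\T^n=(\R/2\pi\Z)^n$ acts by $R_a(\xi,\eta)=(e^{ia}\xi,e^{-ia}\eta)$, and $R_{t\omega}$ is the flow of $H_\omega=\la\omega,I\ra$. A vector is \emph{non-resonant} if its coordinates are independent over $\Q$.

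For a non-empty subset $J$ of $\{1,\dots,n\}$, put
$$P_J=\prod_{j\in J}I_j,\qquad L_J=\{z\in\R^{2n}: I_j=0\text{ for }j\notin J\},\qquad X_J=L_J\cap\{P_J\ne0\}.$$
The \emph{strata} $X_J$ partition $\R^{2n}\setminus\{0\}$. All balls are Euclidean and centred at the origin.

A holomorphic map is \emph{multiplicative} if it has the form $z\mapsto ze^{c(z)}$, the product being taken coordinate by coordinate. If $c=(c',c'')$, its effect on the actions and angles is
\begin{equation}\label{mult}
I_j\mapsto I_j\,e^{c'_j+c''_j},\qquad \theta_j\mapsto\theta_j+\frac{c'_j-c''_j}{2i}.
\end{equation}
Suppose that a sequence of holomorphic maps tends to the identity near a compact set and that each of them preserves every coordinate hyperplane. By Cauchy's inequalities these maps are eventually multiplicative near that set, with exponents tending to zero.

\subsection{Definition}
Fix an open ball $B\subset\C^{2n}$ and a closed subgroup $N\subset\T^n$. Given holomorphic maps $\kappa,u$ from a neighbourhood of $\bar B$ to $\C^n$, put
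$$K_j=I_j\kappa_j,\qquad\Theta_j=\theta_j+u_j,\qquad\Pi=(K,\Theta),\qquad\sigma_\Pi=\sum_j dK_j\wedge d\Theta_j .$$
The form $\sigma_\Pi$ is holomorphic near $\bar B$, since $I_j\,d\theta_j=(\eta_jd\xi_j-\xi_jd\eta_j)/2i$.

\begin{definition}
We call $\Pi$ a \emph{chart} if $\kappa$ and $u$ are real and $N$-invariant and if, near $\bar B$:
\begin{enumerate}[{\rm i)}]
\item $\kappa_j(0)=1$, and $\kappa_j$ has no zero on $\{I_j=0\}$;
\item $\sigma_\Pi$ is non-degenerate;
\item on real points $\kappa_j>0$, and the map $\zeta_\Pi:(\xi_j)\mapsto(\xi_j\sqrt{\kappa_j}\,e^{iu_j})$ is an embedding into $\R^{2n}$.
\end{enumerate}
\end{definition}

The \emph{standard chart} is $(I,\theta)$. A chart need not be injective on the complex domain, and $K$ may be very large there.

We have $K_j=I_j+O(|z|^3)$ and $\sigma_\Pi(0)=\sigma_0$. On real points, $\zeta_\Pi$ preserves the strata, $\zeta_\Pi^*\sigma_0=\sigma_\Pi$ and $I\circ\zeta_\Pi=K$. Hence $\zeta_\Pi$ conjugates the flow of $\la\omega,K\ra$, for the form $\sigma_\Pi$, to $R_{t\omega}$.

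Suppose that $\omega$ has positive coordinates and that $\la\omega,K\ra>1$ on $\partial B\cap\R^{2n}$. Then the image under $\zeta_\Pi$ of $B\cap\R^{2n}$ contains the ellipsoid $\{H_\omega\le1\}$. Indeed it contains $0$, and its boundary does not meet this connected set.

\subsection{Adapted coordinates and rotations}\label{adapted}
Near a point $z\in\bar B$, consider for each $j$ the pair of functions
$$(K_j,\Theta_j)\ \text{ if } I_j(z)\ne0,\qquad(\xi_j\sqrt{\kappa_j}\,e^{iu_j},\ \eta_j\sqrt{\kappa_j}\,e^{-iu_j})\ \text{ if }I_j(z)=0 .$$
These $2n$ functions pull back a constant symplectic form to $\sigma_\Pi$. By ii), they are local coordinates, which we call \emph{adapted}. A change of adapted coordinates acts on each pair separately.

Fix a smaller ball $B'\Subset B$. A \emph{rotation of angle $a\in\R^n$ in the chart $\Pi$} is a real multiplicative map $F$, holomorphic near $\bar B'$ and commuting with $N$, such that
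$$F(\bar B')\subset B,\qquad \Pi\circ F=(K,\Theta+a).$$
The second condition is understood by means of \eqref{mult}. In adapted coordinates, $F$ and the flow of $\la w,K\ra$ are ordinary rotations. Composing $F$ with the time-one map of this flow gives, for small $w\in\R^n$, a rotation of angle $a+w$ in $\Pi$. It tends to $F$ as $w\to0$.

\section{The surgery theorem}

\subsection{Statement of the theorem}
Fix a non-empty set $J$ and a subgroup $\Lambda\subset2\Z^J\subset\Z^n$ such that $\la k,a\ra\in2\pi\Z$ for all $k\in\Lambda$ and $a\in N$. Consider the smooth compactly supported functions of $(I,\theta)\in\R_{>0}^J\times\T^J$ whose Fourier modes lie in $\Lambda$. Let $\Gamma(J,\Lambda)$ be the group generated by their Hamiltonian flows. It acts smoothly on $\R^{2n}$, leaving the variables of index $j\notin J$ unchanged.

\begin{theorem}\label{surgery}
Let $\Pi$ be a chart and $h\in\Gamma(J,\Lambda)$. There is a sequence of charts $\Pi_m=(K^m,\Theta^m)$ such that:
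\begin{enumerate}[{\rm a)}]
\item $\sigma_{\Pi_m}\to\sigma_\Pi$, and $\la w,K^m\ra\to\la w,K\ra$ for every $w\in\R^n$ orthogonal to $\Lambda$, uniformly on $\bar B$;
\item $\zeta_{\Pi_m}\to h\circ\zeta_\Pi$ in the $C^1$ topology on $\bar B\cap\R^{2n}$.
\end{enumerate}
Suppose moreover that $F$ is a rotation of angle $a$ in $\Pi$, with $\la k,a\ra\in2\pi\Z$ for all $k\in\Lambda$. Then one can also arrange that:
\begin{enumerate}[{\rm a)}]\setcounter{enumi}{2}
\item there are rotations $F_m$ of angle $a$ in $\Pi_m$ tending to $F$ uniformly on $\bar B'$.
\end{enumerate}
\end{theorem}

\subsection{Principle of the proof}
We approximate $h$ by an entire symplectomorphism $\Phi$ of the variables $(I,\theta)$. The map $\Phi\circ\Pi$ has the same symplectic form as $\Pi$, but it has essential singularities along $\{P_J=0\}$. We choose $\Phi$ close to the identity on the image of a wall $\{s<|P_J|<s'\}$. On that wall $\Phi\circ\Pi$ and $\Pi$ differ by a small change of variables. We split this change into two factors and use them to glue $\Phi\circ\Pi$, outside the wall, to $\Pi$, inside it. The corrections act on the source, so the size of $\Phi$ outside the wall never enters the estimates.

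\subsection{Entire symplectomorphisms}
Let $\mathcal G$ be the group of transformations of $\C^J\times\C^J$ generated by the maps
$$(I,\theta)\mapsto(I,\theta+\nabla f(I)),\qquad(I,\theta)\mapsto(I-\nabla g(\theta),\theta),$$
where $f$ is a real polynomial and $g$ is a real trigonometric polynomial with modes in $\Lambda$. Every $\Phi\in\mathcal G$ is entire, real and symplectic. It preserves $\la w,I\ra$ when $w\perp\Lambda$. It commutes with $\theta\mapsto\theta+a$ whenever $\la k,a\ra\in2\pi\Z$ for all $k\in\Lambda$. In particular $\Phi-\id$ is $\pi$-periodic in each angle.

We regard $h\in\Gamma(J,\Lambda)$ as a map of $\R^J\times\R^J$, equal to the identity unless all actions are positive.

\begin{lemma}\label{entire}
For each $h\in\Gamma(J,\Lambda)$ there are $\delta>0$ and a sequence $\Phi_m\in\mathcal G$ such that $\Phi_m\to h$ in the $C^1$ topology on compact subsets of $\R^J\times\R^J$, and $\Phi_m\to\id$ uniformly on compact subsets of the complex domain $\{|P_J|<\delta\}$.
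\end{lemma}

\begin{proof}
The conclusion is stable under composition. We may therefore assume that $h$ is the time-one map of a single Hamiltonian $G$. Let $\mathcal P$ be the space of real trigonometric polynomials with modes in $\Lambda$ whose coefficients are polynomials in $I$.

We first find $\delta>0$ and $G_m\in\mathcal P$ that tend to $G$ in $C^2$ on real compact sets, and to $0$ on compact subsets of $\{|P_J|<\delta\}$. Choose $\delta$ so that $P_J\ge4\delta$ on the support of $G$. Choose a smooth function $\chi$, compactly supported in $(3\delta,\infty)$, with $\chi(P_J)G=G$. The entire functions
$$\chi_l(p)=\sqrt{l/\pi}\int_\R\chi(x)e^{-l(p-x)^2}dx$$
tend to $\chi$ in $C^2(\R)$. They tend to $0$ uniformly on $\{|p|\le\delta\}$, because $\operatorname{Re}(p-x)^2\ge3\delta^2$ there for $x\ge3\delta$. Take $G'\in\mathcal P$ close to $G$ in $C^2$ on a large real compact set, then $l$ large, and then a Taylor polynomial $\tilde\chi$ of $\chi_l$ of high degree. The function $\tilde\chi(P_J)G'$ gives the required approximation.

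The time-one maps of the $G_m$ converge in the sense of the lemma. By a diagonal argument, it remains to prove the following. If the flow of $G'\in\mathcal P$ exists up to time one on a compact subset of $\C^J\times\C^J$, then its time-one map is a uniform limit of elements of $\mathcal G$ on a complex neighbourhood of that set.

This is the argument of Anders\'en and Lempert \cite{AL}; compare \cite{Berger1}. For $k\ne0$, every polynomial is the derivative $\partial_kf$ of a polynomial $f$ in the direction $k$. Moreover $\{f,\sin\la k,\theta\ra\}=\pm\partial_kf\cos\la k,\theta\ra$, and similarly with sine and cosine exchanged. So $G'$ is the sum of a polynomial $f_0(I)$ and of finitely many brackets $\{f(I),g(\theta)\}$. Compose the time-$t$ flow of $f_0$ with the corresponding commutators of the time-$\sqrt t$ flows of $f$ and $g$. This gives $A_t\in\mathcal G$ with
$$A_t=\id+tX_{G'}+O(t^{3/2})$$
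locally uniformly, where $X_{G'}$ is the Hamiltonian vector field. By the convergence of Euler's method, $(A_{1/l})^l$ tends to the time-one map of $G'$ near the compact set.
\end{proof}

\subsection{A splitting lemma}
Let $D$ be an open ball and $0<s<s'$. Put
$$D^+=D\cap\{|P_J|>s\},\qquad D^-=D\cap\{|P_J|<s'\},\qquad O=D^+\cap D^- .$$
The next lemma is a multiplicative form of Forstneri\v c's splitting lemma \cite{Forstneric}. We use the following theorem of Henkin and Grauert--Lieb \cite[Chapter 2]{HL}. There is a linear operator $T$, bounded for the supremum norms, such that $\bar\partial Tv=v$ for every bounded smooth $\bar\partial$-closed $(0,1)$-form $v$ on $D$.

\begin{lemma}\label{split}
Let $\gamma_m=ze^{c_m}$ be real maps commuting with $N$, with $c_m\to0$ uniformly on a fixed neighbourhood of $\bar O$. For large $m$ there are real maps $\alpha_m^\pm=ze^{b_m^\pm}$ on $D^\pm$, commuting with $N$, such that
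$$\gamma_m\circ\alpha_m^+=\alpha_m^-\ \text{ on }O,\qquad b_m^-(0)=0,\qquad\sup_{D^\pm}|b_m^\pm|\to0 .$$
\end{lemma}

\begin{proof}
Let $\rho$ be a smooth function equal to $0$ near $\{|P_J|\le s\}$ and to $1$ near $\{|P_J|\ge s'\}$. If $c:O\to\C^{2n}$ is bounded and holomorphic, then $c\,\bar\partial\rho$ extends by zero to a bounded closed form on $D$. Put $g=T(c\,\bar\partial\rho)$ and
$$S^-c=\rho c-g+g(0),\qquad S^+c=(\rho-1)c-g+g(0).$$
These maps are holomorphic on $D^-$ and on $D^+$ respectively. The operators $S^\pm$ are bounded, $S^-c-S^+c=c$ on $O$, and $S^-c(0)=0$.

Call $c$ symmetric if it is $N$-invariant and $c\circ\tau=\tau\circ c$. The $c_m$ are symmetric for large $m$. After averaging over $N$ and $\tau$, we may assume that $S^\pm$ preserve symmetric maps.

By Cauchy's inequalities, for large $m$ the map
$$c\longmapsto c_m\bigl(ze^{S^+c}\bigr)$$
is a contraction of a fixed small ball in the Banach space of bounded symmetric holomorphic maps on $O$. Its fixed point $c$ has norm at most $\sup|c_m|$. Take $b_m^\pm=S^\pm c$. Then $b_m^-=b_m^++c_m\circ\alpha_m^+$, which is the required identity.
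\end{proof}

\subsection{Proof of Theorem \ref{surgery}}
Choose a ball $D\supset\bar B$ such that the conditions defining the chart hold near $\bar D$. Let $\delta$ and $\Phi_m$ be given by Lemma \ref{entire}. We extend $\Phi_m$ by the identity on the variables of index $j\notin J$. Choose $s'$ so small that
$$\Bigl|\prod_{j\in J}K_j\Bigr|<\delta\quad\text{on }\bar D\cap\{|P_J|\le s'\}.$$
Choose $s<s'/C$, where $C\ge1$. In case c), we take for $C$ a bound of $|P_J\circ F/P_J|$ and of its inverse near $\bar B'$.

\smallskip
\emph{The transition map.} On $\bar O$ the actions $I_j$, $j\in J$, do not vanish. The map $(K_j,\Theta_j)_{j\in J}$ sends $\bar O$ into a subset of $\{|P_J|<\delta\}$ that is compact modulo the periods. Near this subset $\Phi_m\to\id$.

Cover $\bar O$ by finitely many domains of adapted coordinates. In each of them, apply $\Phi_m$ to the pairs of index $j\in J$ and fix the other pairs. For large $m$ these local maps agree, by \ref{adapted}. They define a map $\gamma_m$ on a fixed neighbourhood of $\bar O$, and $\gamma_m\to\id$. This map is real, commutes with $N$ and preserves the coordinate hyperplanes. It is therefore multiplicative, with exponent tending to zero, and
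\begin{equation}\label{lift}
\Pi\circ\gamma_m=\Phi_m\circ\Pi .
\end{equation}

\emph{The new chart.} Let $\alpha_m^\pm$ be given by Lemma \ref{split}. Put
\begin{equation}\label{new}
\Pi_m=\Phi_m\circ\Pi\circ\alpha_m^+\ \text{ on }D^+,\qquad\Pi_m=\Pi\circ\alpha_m^-\ \text{ on }D^- .
\end{equation}
By \eqref{lift} the two definitions agree on $O$.

The functions $K^m_j/I_j$ and $\Theta^m_j-\theta_j$ are single-valued and holomorphic on $D$. On $D^-$, and on $D^+$ for $j\notin J$, this follows from \eqref{mult}. On $D^+$ for $j\in J$, it follows from $I_j\ne0$ and the $\pi$-periodicity of $\Phi_m-\id$. These functions are real and $N$-invariant. Condition i) holds because the $\alpha_m^\pm$ preserve the coordinate hyperplanes, $b_m^-(0)=0$, and $D^+$ does not meet $\{I_j=0\}$ for $j\in J$.

Since $\Phi_m$ is symplectic and preserves $\la w,I\ra$ for $w\perp\Lambda$, we have on $D^\pm$
$$\sigma_{\Pi_m}=(\alpha_m^\pm)^*\sigma_\Pi,\qquad\la w,K^m\ra=\la w,K\ra\circ\alpha_m^\pm .$$
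The ball $\bar B$ is the union of a compact subset of $D^+$ and a compact subset of $D^-$. Cauchy's inequalities now give a), and condition ii) for large $m$.

On real compact subsets of $D^+$ we have $\Phi_m\circ\Pi\circ\alpha_m^+\to h\circ\Pi$ in $C^1$, and $h$ keeps the actions of index $j\in J$ positive. On real points of $D^-$ we have $h\circ\Pi=\Pi$, because $h$ is the identity where $P_J<\delta$. Hence the functions $K^m_j/I_j$ are eventually positive near $\bar B\cap\R^{2n}$, and $\zeta_{\Pi_m}\to h\circ\zeta_\Pi$ in $C^1$ there. The limit is an embedding, so iii) holds for large $m$. This proves b).

\smallskip
\emph{The rotations.} Near $\bar B'$, let $U^\pm$ be the set of points $z$ such that both $z$ and $F(z)$ lie in $D^\pm$. Since $Cs<s'$, these two open sets cover $\bar B'$. Shrink them to relatively compact subsets that still cover $\bar B'$, and put
$$F_m=(\alpha_m^\pm)^{-1}\circ F\circ\alpha_m^\pm\quad\text{on }U^\pm .$$
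In adapted coordinates $F$ is the rotation of angle $a$, which commutes with $\Phi_m$. So $F$ commutes with $\gamma_m$ near $U^+\cap U^-$, and the two definitions agree. Clearly $F_m\to F$, and \eqref{new} gives $\Pi_m\circ F_m=(K^m,\Theta^m+a)$. This proves c). \qed

\section{Spreading the invariant tori}

\subsection{Statement}
Let $J$ and $\Lambda\ne0$ be as above, and let $V\subset\R^J$ be the span of $\Lambda$. Let $\Delta=(I^0+V)\cap\R_{>0}^J$ be a non-empty bounded slice. For $0<E_1\le E_2$ put
$$\mathcal C=\bigcup_{E_1\le E\le E_2}E\bar\Delta .$$
The slices $E\bar\Delta$ are disjoint, and $\Gamma(J,\Lambda)$ preserves each set $E\bar\Delta\times\T^J$. We write $\M$ for the average over $\theta\in\T^J$, and $\|\cdot\|$ for the supremum norm on $\mathcal C$.

\begin{proposition}\label{spread}
Let $\psi$ be continuous on $\mathcal C\times\T^J$. Assume that $\psi$ vanishes where $P_J=0$ and has mean zero on each $E\Delta\times\T^J$. Then for every $\e>0$ there is $h\in\Gamma(J,\Lambda)$ with $\|\M(\psi\circ h)\|<\e$.
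\end{proposition}

The estimate holds on \emph{every} torus, and this is what will let us find all invariant measures. The proof makes the actions perform a random walk.

\subsection{Markov operators}
Let $g$ be the time-one map of a Hamiltonian $G$ as in the definition of $\Gamma(J,\Lambda)$. For $f\in C(\mathcal C)$ put $T_gf=\M(f\circ g)$. This is a positive operator fixing the constants, so it has norm one. Let $\mathcal S\subset C(\mathcal C)$ be the closure of the set of functions $\M(\psi\circ h)$, $h\in\Gamma(J,\Lambda)$.

\begin{lemma}\label{markov}
$T_g\mathcal S\subset\mathcal S$.
\end{lemma}

\begin{proof}
Write $g(I,\theta)=(g'(I,\theta),\theta+g''(I,\theta))$. The time-one map of $G(I,m\theta)/m$ belongs to $\Gamma(J,\Lambda)$ and equals
$$g_m(I,\theta)=\bigl(g'(I,m\theta),\ \theta+g''(I,m\theta)/m\bigr).$$
As $m\to\infty$, the pair $(m\theta,\theta)$ equidistributes in $\T^J\times\T^J$. For any continuous $\psi'$ it follows that $\M(\psi'\circ g_m)\to T_g\M\psi'$, uniformly on $\mathcal C$. Take $\psi'=\psi\circ h$ and recall that $T_g$ is continuous.
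\end{proof}

\subsection{Proof of Proposition \ref{spread}}
Put $f=\M\psi\in\mathcal S$. By Lemma \ref{markov}, it suffices to find $g$ and $l$ such that $\|T_g^lf\|$ is small. As the operators have norm one, we may replace $f$ by a uniform approximation. We may thus assume the following. The function $f$ is smooth and has mean zero on each slice, and the functions $f_E(I)=f(EI)$ are supported in a fixed compact subset of a smooth convex domain $\Delta'\Subset\Delta$.

Let $k_1,\dots,k_d$ be a basis of $\Lambda$, and give $V$ the Euclidean structure for which it is orthonormal. Choose a radial bump function $\beta_0$ on $\T^d$ whose support has at most half the total volume. Normalise it so that the mean of $\partial_i\beta_0\,\partial_j\beta_0$ is $\delta_{ij}$. Put $\beta(\theta)=\beta_0(\la k_1,\theta\ra,\dots,\la k_d,\theta\ra)$.

Given $\chi\in C_c^\infty(\Delta)$, extend it to $\mathcal C$ homogeneously of degree one, and then to a smooth function with compact support in $\R^J_{>0}$. Let $T_t$ be the operator attached to the time-$t$ map of $\chi(I)\beta(\theta)$. The Hamiltonian vector field $X$ of this function is divergence free, and $\dot I=-\chi\nabla\beta$. For smooth $v(I)$ we therefore have $\M(Xv)=0$ and $\M(X^2v)=\mathcal Lv$, where
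$$(\mathcal Lv)_E=\operatorname{div}(\chi^2\nabla v_E)\quad\text{on }\Delta .$$
By Taylor's formula,
\begin{equation}\label{taylor}
\bigl\|2t^{-2}(T_t-1)v-\mathcal Lv\bigr\|\to0\quad\text{as }t\to0 .
\end{equation}

We now choose $v$ and $\chi$ so that $\mathcal Lv$ is close to $f$. Since $f_E$ has mean zero, the Neumann problem
$$\operatorname{div}\nabla v_E=f_E\ \text{ in }\Delta',\qquad\partial_\nu v_E=0\ \text{ on }\partial\Delta'$$
has a solution that is smooth on $\overline{\Delta'}\times[E_1,E_2]$. Extend it smoothly.

Let $r$ be the distance to $\partial\Delta'$, and let $\varrho>0$ be small. Let $\chi_0:\R\to[0,1]$ be a fixed smooth function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Take $\chi=\chi_0(\log r/\log\varrho)$ in $\Delta'$, and $\chi=0$ outside. Then $\chi=1$ on the support of $f_E$, so
$$(\mathcal Lv-f)_E=\la\nabla\chi^2,\nabla v_E\ra .$$
The boundary condition gives $\la\nabla r,\nabla v_E\ra=O(r)$, while $d\chi^2/dr=O(1/(r|\log\varrho|))$. Hence $\|\mathcal Lv-f\|=O(1/|\log\varrho|)$. Given $\e'>0$, we can therefore fix $\varrho$, and then $t$ by \eqref{taylor}, so that
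$$\|f-(T_t-1)\tilde v\|<\e',\qquad\text{where }\tilde v=2t^{-2}v .$$

Finally, the flow fixes every point at which $\theta$ lies outside the support of $\beta$. Hence $T_t=\frac12(1+T')$, where $T'$ is positive and fixes the constants. The binomial formula gives
$$\|T_t^l(T_t-1)\|\le2^{-l-1}\sum_{j=0}^{l+1}\left|\binom lj-\binom l{j-1}\right|\longrightarrow0\quad\text{as }l\to\infty .$$
Thus $\|T_t^lf\|<2\e'$ for large $l$. \qed

\section{Ergodic equilibria}

\subsection{Statement of the theorem}

\begin{theorem}\label{flows}
Let $n\ge2$ and let $N\subset\T^n$ be a finite subgroup, for instance the trivial one. There is a residual set of non-resonant vectors $\omega\in\R^n_{>0}$ with the following property. For every $\e>0$ and every ball $B_0\subset\C^{2n}$ containing the real ellipsoid $\{H_\omega\le2\}$, there is a real, $N$-invariant, holomorphic Hamiltonian $H$ on $(B_0,\sigma_0)$ such that:
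\begin{enumerate}[{\rm i)}]
\item $H=H_\omega+O(|z|^3)$, and $|H-H_\omega|<\e$ on $B_0$;
\item for every $E\in(0,1]$, the real level $\{H=E\}$ is a strictly convex sphere on which the flow is ergodic for the Liouville measure;
\item each of these levels contains, for every non-empty $J\subset\{1,\dots,n\}$, an invariant analytic sphere of dimension $2|J|-1$, and the ergodic invariant probability measures on the level are exactly the Liouville measures of these $2^n-1$ spheres.
\end{enumerate}
\end{theorem}

\subsection{Principle of the proof}
Following Fathi and Herman \cite{FH}, we use Baire's theorem in the closure of a set of integrable systems. We let the symplectic form vary along with the Hamiltonian, and we straighten it at the end. Surgery is performed at rational frequencies. Generic frequencies are recovered from the following lemma.

\begin{lemma}\label{baire}
Let $p:\X\to\mathcal Y$ be a continuous map of Polish spaces such that the image of every non-empty open set has non-empty interior. If $\mathcal R\subset\X$ is a dense $G_\delta$ and $W\subset p(\X)$ is open, then $p(\mathcal R)\cap W$ is residual in $W$.
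\end{lemma}

\begin{proof}
The preimage of a closed nowhere dense set is closed and nowhere dense. So preimages of meagre sets are meagre, and $p(\mathcal R)$ is non-meagre in every non-empty open subset of $W$. Being analytic, $p(\mathcal R)$ has the Baire property by the Lusin--Sierpi\'nski theorem \cite{Kechris}. The conclusion follows.
\end{proof}

\subsection{Proof of Theorem \ref{flows}}
Fix $\omega^0\in\R^n_{>0}$ and a ball $B$ such that $\frac14B$ contains the real ellipsoid $\{H_{\omega^0}\le3\}$. Consider the separable Banach space of triples $(\omega,H,\sigma)$, where $\omega\in\R^n$ and the function $H$ and the $2$-form $\sigma$ are holomorphic on $B$ and continuous on $\bar B$. Call \emph{integrable} a triple of the form
$$(\omega,\la\omega,K\ra,\sigma_\Pi),\qquad\Pi\text{ a chart}.$$
For small $\e_0>0$, let $\X$ be the closure of the set of integrable triples at distance less than $\e_0$ from $(\omega^0,H_{\omega^0},\sigma_0)$.

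Every element of $\X$ is real and $N$-invariant, and satisfies $H=H_\omega+O(|z|^3)$, $d\sigma=0$ and $\sigma(0)=\sigma_0$. For $\e_0$ small, $\sigma$ is symplectic, $H>1$ at real points outside $\frac14B$, and $H$ is strictly convex on the real points of $\frac12B$.

The subspaces $L_J$ are symplectic for $\sigma$. They are invariant under the flow, since this holds for integrable triples and is a closed condition. For $0<E\le1$, the set
$$\Sigma_{J,E}=L_J\cap\{H=E\}$$
is therefore an invariant sphere of dimension $2|J|-1$. Its normalised Liouville measure $\ell_{J,E}$ has a smooth positive density and depends continuously on $(H,\sigma,E)$.

\smallskip
\emph{Open sets.} Let $|J|\ge2$, and let $\varphi$ be a continuous function on $L_J\cap\bar B$ that vanishes where $P_J=0$. Put
$$\varphi_E=\varphi-\frac{\ell_{J,E}(\varphi)}{\ell_{J,E}(P_J)}\,P_J .$$
For an integer $q\ge1$, let $\mathcal U(J,\varphi,q)\subset\X$ be defined by the following condition: for every $E\in[1/q,1]$, every invariant probability measure $\mu$ on $\Sigma_{J,E}$ satisfies $|\mu(\varphi_E)|<1/q$. A weak limit of invariant measures of converging flows is invariant, so the complement of $\mathcal U(J,\varphi,q)$ is closed.

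\smallskip
\emph{Density.} Every non-empty open subset of $\X$ contains an integrable triple $(\omega,H,\sigma_\Pi)$ at distance less than $\e_0$ from the base point. Keeping $\Pi$ fixed, we may assume that $\omega\in\Q^n$. Put
$$\Lambda=\{k\in2|N|\,\Z^J:\la k,\omega\ra=0\},\qquad\Delta=\{I\in\R^J_{>0}:\la\omega,I\ra=1\}.$$
Because $\omega$ is rational, $\Lambda$ spans the direction of $\Delta$.

The map $\zeta_\Pi$ sends $\ell_{J,E}$ to the uniform measure on $E\Delta\times\T^J$. Define $\psi$ by $\psi(\zeta_\Pi(z))=\varphi_{H(z)}(z)$. It satisfies the hypotheses of Proposition \ref{spread} with $[E_1,E_2]=[1/q,1]$. So there is $h\in\Gamma(J,\Lambda)$ with
\begin{equation}\label{small}
\|\M(\psi\circ h^{-1})\|<1/q .
\end{equation}
Let $\Pi_m$ be the charts given by Theorem \ref{surgery} for this $h$. Since $\omega\perp\Lambda$, we can choose non-resonant vectors $\omega_m\to\omega$, converging so fast that
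$$(\omega_m,\la\omega_m,K^m\ra,\sigma_{\Pi_m})\longrightarrow(\omega,H,\sigma_\Pi).$$
For the $m$-th triple, the ergodic measures on $\Sigma_{J,E}$ are the images under $\zeta_{\Pi_m}^{-1}$ of the uniform measures on the tori $I=\mathrm{const}$. This includes the lower-dimensional tori, on which some actions vanish.

Now $\zeta_{\Pi_m}^{-1}\to\zeta_\Pi^{-1}\circ h^{-1}$ uniformly near $\{H_\omega\le1\}$, and the functions $\varphi_E$ of the $m$-th triple converge uniformly to those of the limit. By \eqref{small} and the compactness of $\mathcal C$, the $m$-th triple lies in $\mathcal U(J,\varphi,q)$ for large $m$. So this open set is dense.

\smallskip
\emph{The invariant measures.} Let $\mathcal R$ be the intersection of the sets $\mathcal U(J,\varphi,q)$ over all $J$ with $|J|\ge2$, all $q$, and a countable dense set of functions $\varphi$. It is a dense $G_\delta$ in $\X$. For a triple in $\mathcal R$, every invariant probability measure $\mu$ on $\Sigma_{J,E}$ satisfies
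$$\mu(\varphi)=\frac{\mu(P_J)}{\ell_{J,E}(P_J)}\,\ell_{J,E}(\varphi)$$
for all continuous $\varphi$ vanishing where $P_J=0$. Thus $\ell_{J,E}$ is the only invariant probability measure carried by $X_J\cap\{H=E\}$, and in particular it is ergodic. For $|J|=1$ this is clear, as $\Sigma_{J,E}$ is a periodic orbit. The strata are invariant, so every ergodic measure is carried by one of them. This gives ii) and iii) for the pair $(H,\sigma)$.

\smallskip
\emph{Conclusion.} Apply Moser's method to the path $\sigma_0+t(\sigma-\sigma_0)$, using the radial primitive of $\sigma-\sigma_0$. It gives a real holomorphic embedding $\phi:\frac12B\to B$, commuting with $N$, such that
$$\phi^*\sigma=\sigma_0,\qquad\phi=\id+O(\e_0),\qquad\phi(z)=z+O(|z|^2).$$
Then $H\circ\phi$ satisfies ii) and iii) for the form $\sigma_0$. It equals $H_\omega+O(|z|^3)$ and is $O(\e_0)$-close to $H_\omega$ on $\frac12B$.

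The projection of $\X$ to the frequency $\omega$ satisfies the hypothesis of Lemma \ref{baire}, because $\omega$ can be varied with the chart fixed. Its image contains a neighbourhood of $\omega^0$, as the standard chart shows. Now $\omega^0$ is arbitrary, $B$ is arbitrarily large and $\e_0$ is arbitrarily small. So for each integer $r$, the following set is residual in $\R^n_{>0}$: the set of $\omega$ for which the conclusion holds with $\e=1/r$ on some ball of radius at least $r$ containing the ellipsoid. We intersect these sets with the set of non-resonant vectors. \qed

\section{Toric manifolds}

\subsection{Statement of the theorem}
By Delzant's theorem \cite{Delzant}, a compact connected symplectic toric manifold can be written
$$M=\{z\in\R^{2n}:I\in Q\}/N,\qquad Q=(I^0+V)\cap\R^n_{\ge0}.$$
Here $N\subset\T^n$ is a subtorus, $V$ is the orthogonal complement of its Lie algebra, the polytope $Q$ is compact, and $N$ acts freely on $\{I\in Q\}$. This description gives $M$ an analytic structure, and the torus $\T^n/N$ acts on $M$ by \emph{rotations} $R_a$. Above each closed face of $Q$ lies a toric submanifold. The vertices give the fixed points of the action.

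\begin{theorem}\label{maps}
For a residual set of $a\in\T^n/N$, the rotation $R_a$ is a $C^\infty$ limit of real analytic Hamiltonian diffeomorphisms $f$ of $M$ with the following properties.
\begin{enumerate}[{\rm i)}]
\item For each face of $Q$, the map $f$ has an invariant analytic symplectic submanifold, which is a small deformation of the toric submanifold above that face.
\item The ergodic invariant probability measures of $f$ are exactly the normalised volumes of these submanifolds. In particular $f$ is ergodic on $M$, and its only periodic points are the fixed points attached to the vertices.
\item At these fixed points, $f$ has the same eigenvalues as $R_a$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{maps}}
We work upstairs, with $N$-invariant charts. Since $Q$ is compact, there is $w\perp V$ with positive coordinates and $\la w,I^0\ra=1$. Choose $B$ so that $\frac14B$ contains the real ellipsoid $\{H_w\le3\}$, and put $B'=\frac34B$. Fix $a^0\in\R^n$.

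Call \emph{integrable} a quadruple $(a,F,\sigma,\nu)$ in which, for some chart $\Pi$, the map $F$ is a rotation of angle $a$ in $\Pi$, $\sigma=\sigma_\Pi$, and $\nu=K$ modulo $V\otimes\C$. We use the supremum norms, on $\bar B'$ for $F$ and on $\bar B$ for $\sigma$ and $\nu$. Let $\X$ be the closure of the set of integrable quadruples at distance less than $\e_0$ from the one given by the standard chart and $R_{a^0}$.

The following properties pass to the closure. The map $\nu$ is the moment map of $N$ for $\sigma$ that vanishes at $0$. The map $F$ commutes with $N$ and preserves $\sigma$, $\nu$ and each $L_J$.

Let $\Sigma_J$ be the set of points of $L_J\cap B$ at which $\nu=I^0$ modulo $V$. The freeness of the action says that this is a regular level for the standard structure. So, for small $\e_0$, it is a small deformation of $L_J\cap\{I\in Q\}$, and it is non-empty exactly when the open face
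$$\Delta_J=(I^0+V)\cap\R^J_{>0}$$
is non-empty. In that case $\Sigma_J$ carries a normalised Liouville measure $\ell_J$, which is invariant under $F$ and $N$ and depends continuously on the quadruple. For an integrable quadruple, $\zeta_\Pi$ sends $\ell_J$ to the uniform measure on $\Delta_J\times\T^J$. If $\Delta_J$ is a vertex, $\Sigma_J$ is a single $N$-orbit.

Suppose $\dim\Delta_J\ge1$, and let $\varphi$ be as before. Put $\varphi_1=\varphi-P_J\,\ell_J(\varphi)/\ell_J(P_J)$. Let $\mathcal U(J,\varphi,q)$ be the set of quadruples such that $|\mu(\varphi_1)|<1/q$ for every probability measure $\mu$ on $\Sigma_J$ that is invariant under $F$ and $N$. It is open, as before.

To prove that it is dense, start from an integrable quadruple. By \ref{adapted}, we may assume that $pa\in2\pi\Z^n$ for some even integer $p>0$. The lattice
$$\Lambda=p\Z^J\cap V$$
spans the direction of $\Delta_J$, and its characters are trivial on $N$ and on $a$. Apply Proposition \ref{spread}, with $E_1=E_2=1$, to $\psi=\varphi_1\circ\zeta_\Pi^{-1}$. It gives $h$ satisfying \eqref{small}.

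Theorem \ref{surgery}, including c), then gives integrable quadruples converging to the initial one, with $\zeta_{\Pi_m}\to h\circ\zeta_\Pi$. Here $\nu$ converges because $V^\perp$ is orthogonal to $\Lambda$. Using \ref{adapted} again, change the angle of the $m$-th quadruple very slightly, so that it generates a dense subgroup of $\T^n$. The ergodic measures are then the images under $\zeta_{\Pi_m}^{-1}$ of the uniform measures on tori. By \eqref{small}, these quadruples lie in $\mathcal U(J,\varphi,q)$ for large $m$.

We conclude, as in the proof of Theorem \ref{flows}, that there is a dense $G_\delta$ subset $\mathcal R\subset\X$ on which $\ell_J$ is the only probability measure on $\Sigma_J\cap X_J$ invariant under $F$ and $N$.

Let $\phi$ be the map given by Moser's method. It commutes with $N$ and fixes $0$, so $\nu\circ\phi=I$ modulo $V$. Hence $\phi^{-1}\circ F\circ\phi$ descends to an analytic symplectomorphism $f$ of $M$, which is $O(\e_0)$-close to $R_{a^0}$ in each $C^r$ norm. It is Hamiltonian because $M$ is simply connected. The invariant measures of $f$ correspond to the measures upstairs that are invariant under $F$ and $N$. This gives i) and ii).

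For an integrable quadruple, $f$ is conjugate to $R_a$ by a diffeomorphism respecting the vertices. So iii) holds for integrable quadruples, and on all of $\X$ by continuity.

Finally, apply Lemma \ref{baire} to the projection of $\X$ to the class of $a$ in $\T^n/N$. Its hypothesis follows from \ref{adapted}. Let $a^0$ vary, and intersect the resulting residual sets along a sequence of precisions tending to zero. \qed

\section{Applications}

\subsection{Back to Herman's conjecture}
A \emph{quasi-periodic torus} is an embedded invariant torus on which the flow is topologically conjugate to a minimal linear flow.

\begin{corollary}
For every $n\ge2$ and a residual set of $\omega\in\R^n_{>0}$, there is a real analytic Hamiltonian $H=H_\omega+O(|z|^3)$ with no quasi-periodic torus of dimension at least two in $\{H\le1\}$. It has exactly $n$ periodic orbits on each level $\{H=E\}$, $0<E\le1$. Each continuous first integral on $\{H\le1\}$ is a function of $H$.
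\end{corollary}

\begin{proof}
A quasi-periodic torus, or a periodic orbit, is the support of an ergodic measure on one level. By Theorem \ref{flows} it is a sphere of dimension $2|J|-1$, and this forces $|J|=1$. The last assertion holds because each level contains a dense orbit.
\end{proof}

This answers the question of \cite{FKr} recalled in the introduction. Herman stated his conjecture for maps, and the corresponding result is the following.

\begin{corollary}
For every $d\ge1$ and a residual set of $\vartheta\in\T^d$, there is a germ of real analytic symplectomorphism of $(\R^{2d},0)$ with eigenvalues $e^{\pm i\vartheta_j}$, and a neighbourhood $U$ of $0$, with the following properties. Almost every point of $U$ eventually leaves $U$, and every non-empty compact invariant subset of $U$ contains $0$. In particular the fixed point is Lyapunov unstable and $U\setminus\{0\}$ contains no invariant torus.
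\end{corollary}

\begin{proof}
Apply Theorem \ref{maps} to $\C\mathbb P^d$, and take an analytic Darboux chart at one of the fixed points. The eigenvalues of $R_a$ at that point identify the acting torus with $\T^d$. Choose $U$ so small that it contains none of the other invariant submanifolds of i). The first assertion follows from ergodicity. A non-empty compact invariant subset of $U$ carries an ergodic measure, and by ii) this can only be the Dirac mass at $0$.
\end{proof}

\subsection{Finsler metrics}
Katok's smooth ergodic Finsler metrics \cite{Katok} have an analytic counterpart on the two-sphere.

\begin{corollary}
Arbitrarily close to the round metric on $S^2$ there are real analytic, non-reversible Finsler metrics whose geodesic flow is ergodic and has exactly two closed orbits.
\end{corollary}

\begin{proof}
The cotangent bundle of $S^2$ minus the zero section is isomorphic to $(\R^4\setminus\{0\})/\pm1$, by an analytic symplectomorphism that commutes with the dilations and takes the round norm to a multiple of $I_1+I_2$; see \cite{HP}. Apply Theorem \ref{flows} with $n=2$, $N=\{\pm1\}$ and $\omega$ close to the corresponding multiple of $(1,1)$. The level $\{H=1\}$ descends to an analytic hypersurface that is $C^\infty$-close to the round unit cotangent bundle. It is therefore fibrewise strictly convex and defines a Finsler metric.

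The geodesic flow of this metric is a smooth time change of the flow of $H$ on the quotient. Such a change preserves ergodicity and periodic orbits. The two periodic orbits upstairs are each invariant under $N$, so they give exactly two closed orbits.

If the metric were reversible, these two orbits would be the two orientations of one closed geodesic. They lie close to the two coordinate circles, whose periods $2\pi/\omega_1$ and $2\pi/\omega_2$ are distinct. Their lengths are therefore distinct when $\e$ is small, and the metric is not reversible.
\end{proof}

\end{document}
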